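\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\frX}{\mathfrak X}
\newcommand{\calD}{\mathcal D}
\newcommand{\calL}{\mathcal L}
\newcommand{\calW}{\mathcal W}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\SDiff}{\operatorname{SDiff}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Waves, Commutators, and Two-Generation\\ on Closed Manifolds}
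\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every closed connected manifold $M$, we show that each nonidentity
element of $\Diff_0(M)$ belongs to a pair of diffeomorphisms generating a
$C^\infty$-dense subgroup. The same holds for the exact volume-preserving
group and for the Hamiltonian group. In all three cases, a generic pair of
vector fields generates a dense Lie algebra. For $\SDiff_0(M)$ and
$\Symp_0(M)$ we determine the least number of diffeomorphisms, and the least
number of flows, that generate a dense subgroup.

The proof adds a small wave of high frequency to one vector field and
isolates it by a polynomial in the adjoint action of the other. This gives
density on a small open set, and a flow whose orbits pass through that set
makes the conclusion global. A nested commutator with small support then
allows the flow to be replaced by a single diffeomorphism.
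\end{abstract}

\section{Introduction}

A \emph{partner} of an element $f$ of a diffeomorphism group is a second
element $g$ such that $f$ and $g$ generate a $C^\infty$-dense subgroup.
There is a parallel notion for flows. DeTurck \cite{DeTurck} showed that
rotation of $S^n$, $n\ge2$, in a coordinate plane has a partner flow both in
$\Diff_0(S^n)$ and in $\SDiff_0(S^n)$. Jiang and Chen \cite{JiangChen} then
found two flows generating a dense subgroup of $\Diff_0(M)$ on every compact
homogeneous space. Both arguments use the representation theory of a
transitive compact group. We show that no symmetry is needed, that two single
diffeomorphisms can replace the two flows, and that one of the two can be
prescribed.

Let $M$ be a closed connected smooth manifold of dimension $n$. We consider
three cases:
\begin{enumerate}[leftmargin=4.5em,itemsep=0pt]
\item[(Diff)] $n\ge1$, and $M$ carries no further structure;
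\item[(Vol)] $n\ge2$, and $M$ carries a volume form $\omega$;
\item[(Symp)] $n\ge2$, and $M$ carries a symplectic form $\omega$.
\end{enumerate}
Write $\frX$ for the Lie algebra of smooth vector fields preserving the
structure. In the last two cases put $q=\deg\omega$, and call
$$
  [\iota_X\omega]\in H^{q-1}(M;\R)
$$
the \emph{class} of $X\in\frX$. In case (Diff) every field has class zero by
convention. Let $\g\subset\frX$ be the closed subalgebra of fields of class
zero, and let $G$ be the group of time-one maps of time-dependent fields in
$\g$. Thus $G$ is, respectively,
$$
  \Diff_0(M),\qquad \SDiff_{\mathrm{ex}}(M),\qquad \Ham(M).
$$
The exact volume-preserving group $\SDiff_{\mathrm{ex}}(M)$ is all of
$\SDiff_0(M)$ when $b_1(M)=0$, and in particular on spheres. The flow of $X$
is denoted by $\Phi_X^t$. Unless another topology is named, we use the
$C^\infty$ topology, and \emph{generic} means outside a meager set.

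\begin{theorem}\label{thm:main}
In each of the three cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item for every $f\in G$ with $f\ne\id$ there are arbitrarily small
$Y\in\g$ such that the two diffeomorphisms $f$ and $\Phi_Y^1$ generate a
dense subgroup of $G$;
\item for a generic pair $(X,Y)\in\g\times\g$, the Lie algebra $\Lie\{X,Y\}$
is dense in $\g$, and the flows of $X$ and $Y$ generate a dense subgroup of
$G$.
\end{enumerate}
In particular, $G$ has a dense subgroup generated by two elements, and the
flow of every nonzero field in $\g$ has a partner flow.
\end{theorem}

The element $f$ may be an involution, or it may be supported in a tiny ball.
One generator never suffices, because $G$ is not abelian. Nor can one ask in
general for a common partner of two prescribed elements. If $\chi(M)\ne0$,
every $g\in G$ has a fixed point, and of two diffeomorphisms with disjoint
supports at least one also fixes that point.

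In cases (Vol) and (Symp), let $G^+$ denote the full group $\SDiff_0(M)$ or
$\Symp_0(M)$. The flux homomorphism identifies $G^+/G$ with
$H^{q-1}(M;\R)/\Pi$, where $\Pi$ is the flux group, a discrete subgroup. This
quotient is the only obstruction to two-generation.

\begin{theorem}\label{thm:flux}
Put $b=b_1(M)-\operatorname{rank}\Pi$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The least number of diffeomorphisms generating a dense subgroup of
$G^+$ is $\max\{2,b+1\}$.
\item The least number of flows generating a dense subgroup of $G^+$ is
$\max\{2,b\}$ if $\Pi=0$, and $\max\{2,b+1\}$ otherwise.
\end{enumerate}
\end{theorem}

For example, two diffeomorphisms suffice for the volume-preserving group of a
torus. On an oriented surface of genus $\gamma\ge2$, where $\Pi=0$, the
area-preserving group requires exactly $2\gamma+1$ diffeomorphisms or
$2\gamma$ flows.

Theorem~\ref{thm:main}(b) comes from a local construction. Where $X\ne0$, we
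add to $Y$ a wave of very small amplitude that oscillates rapidly along the
orbits of $X$. A polynomial in $\ad_X$ separates the cosine and sine parts of
the wave from $Y$, with an error smaller than any prescribed power of the
wavelength. The bracket of these two parts does not oscillate, and we have
enough control over it to generate locally.

Theorem~\ref{thm:main}(a) is proved in two stages. In the first, the partner
is allowed to be a flow.

\begin{proposition}\label{prop:flow}
Let $f\ne\id$ be a structure-preserving diffeomorphism of $M$. In every class
there is a field $Y\in\frX$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item the closure of the group generated by $f$ and the flow of $Y$ contains
$G$;
\item $Y$ vanishes on an open set $B$ containing a point $p$ with
$Y(f(p))\ne0$.
\end{enumerate}
\end{proposition}

Here the waves are filtered with the help of $f^*Y$. They give information
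only near the support of $f$, so the orbits of $Y$ must be arranged to carry
that information over $M$. The open set of zeros in (b) is reserved for the
second stage.

\begin{proposition}\label{prop:discrete}
Let $f$ and $Y$ be as in Proposition~\ref{prop:flow}. There are arbitrarily
large integers $N$, and for each of them arbitrarily small $Z\in\g$, such
that the closure of the group generated by $f$ and $\Phi^1_{Y/N+Z}$ contains
$G$.
\end{proposition}

A nested commutator of conjugates of $\Phi_Y^{1/N}$ can be made to move only
points of $B$. We store four vector fields in $Z$, on four translates of a
small cube under powers of this commutator. Further commutators retrieve them
and produce whole flows in the closure of the two-generator group.

Finite topological generation of $\Diff_0(M)$ is due to Lukatskii, who
obtained two generators on spheres, real projective spaces, and tori; see
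\cite{Luk78,Luk79} and the account in \cite[Section~1]{JiangChen}. For
general compact homogeneous spaces, \cite{JiangChen} gives three
diffeomorphisms. Akhmedov \cite[end of Section~2]{Akhmedov} suggested that two
should suffice on closed manifolds, and Theorem~\ref{thm:main}(a) confirms
this for every connected one. Unlike the generators in \cite{DeTurck}, ours
are not explicit, since their construction uses Baire's theorem.

Section~\ref{sec:local} reduces density to a local condition.
Section~\ref{sec:waves} introduces the waves and proves
Theorem~\ref{thm:main}(b). Sections~\ref{sec:steer} and~\ref{sec:flow} prove
Proposition~\ref{prop:flow}. Section~\ref{sec:discrete} proves
Proposition~\ref{prop:discrete} and finishes both theorems.
Section~\ref{sec:related} records the origins of the methods.

\section{Potentials, local algebras, and closed subgroups}\label{sec:local}

We treat an area form as a symplectic form, so from now on $n\ge3$ in case
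(Vol).

In cases (Vol) and (Symp), contraction with $\omega$ identifies vectors with
$(q-1)$-forms. A \emph{potential} is a $(q-2)$-form $a$, and its field $Pa$
is defined by $\iota_{Pa}\omega=da$. In case (Diff), a potential is a vector
field and $Pa=a$. In every case $P$ is a local linear operator with image
$\g$, and it commutes with structure-preserving diffeomorphisms. For
structure-preserving fields $X,Y$, even locally defined ones,
\begin{equation}\label{eq:brackets}
  [X,Pa]=P(L_Xa),
  \qquad
  [X,Y]=P(\iota_X\iota_Y\omega),
\end{equation}
the second formula applying when $\omega$ is present.

For open $U\subset M$, define Lie algebras
$$
  \g(U)=\{Pa: a\text{ has compact support in }U\},
  \qquad
  \g'(U)=[\g(U),\g(U)].
$$
Both are invariant under $\ad_X$ for every $X\in\frX$.

A chart is \emph{adapted} if $\omega$ has constant coefficients in it; in
case (Diff) every chart is adapted. A \emph{cube} is a relatively compact
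open coordinate cube in an adapted chart. The flow-box theorem, in its
ordinary, volume-preserving, or symplectic form, says that near a point where
$X\in\frX$ is nonzero there is an adapted chart in which $X=\partial_1$.

A structure-preserving field on a coordinate cube or ball $U$ has a
potential. Cutting off the potential gives an element of $\g(U)$ that agrees
with the field near any given compact subset. In particular, $\g(U)$ spans
the tangent spaces of any open set $U$. If $U$ is connected and $n\ge2$, the
flows of $\g(U)$ therefore generate a group that is transitive on $k$-tuples
of distinct points of $U$, for every $k$; see \cite{Boothby}. On the circle,
$G$ is still transitive on pairs of distinct points.

For diffeomorphisms we write $[u,v]=v^{-1}u^{-1}vu$. The next lemma is the
standard consequence of the Trotter formula, the commutator formula, and time
slicing; the estimates, in every $C^k$ topology, are in
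\cite[Section~7]{DeTurck}.

\begin{lemma}\label{lem:closed}
For a closed subgroup $H\subset\Diff(M)$, let $\calL(H)$ be the set of smooth
vector fields whose flows lie in $H$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\calL(H)$ is a closed Lie algebra, invariant under $H$.
\item If $[\Phi_X^t,\Phi_Y^t]\in H$ for all $t$, then $[X,Y]\in\calL(H)$.
\item If $\g\subset\calL(H)$, then $G\subset H$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cube}
Let $U$ be a cube. The fields $[\partial_j,Z]$, with $1\le j\le n$ and
$Z\in\g(U)$, generate the Lie algebra $\g'(U)$. Moreover,
$[\g'(U),\g'(U)]=\g'(U)$.
\end{lemma}

\begin{proof}
Let $\g_0(U)$ be the span of these fields. Cutting off $\partial_j$ shows
that $\g_0(U)\subset\g'(U)$. We have $[\partial_j,Pa]=P(\partial_ja)$, and a
compactly supported function on $U$ with integral zero is a sum of partial
derivatives of compactly supported functions. Hence
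$$
  \g_0(U)=\Bigl\{Pa:\ \supp a\subset U,\ \int_Ua\,dx=0\Bigr\},
$$
where the integral is taken coefficient by coefficient.

Given potentials $a_1,a_2$ supported in $U$, choose potentials $b_1,b_2$ with
the same respective integrals, supported in two disjoint balls in
$U\setminus(\supp a_1\cup\supp a_2)$. Then
$$
  [Pa_1,Pa_2]=[P(a_1-b_1),P(a_2-b_2)].
$$
Thus $\g'(U)\subset[\g_0(U),\g_0(U)]$, which proves both statements.
\end{proof}

Let $\calL$ be a linear space of vector fields. Call a point \emph{good} for
$\calL$ if it has an open neighborhood $U$ with $\g'(U)\subset\calL$. The good
points form an open set. When $\calL=\calL(H)$, this set is invariant under
every structure-preserving element of $H$.

\begin{lemma}\label{lem:glue}
If every point of an open set $\Omega$ is good for $\calL$, then
$\g'(\Omega)\subset\calL$. If every point of $M$ is good, then
$\g\subset\calL$.
\end{lemma}

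\begin{proof}
Given two potentials with compact support in $\Omega$, split them by a
partition of unity so fine that any two pieces whose supports meet are
supported in a common $U$ with $\g'(U)\subset\calL$. Expanding the bracket
proves the first assertion.

For the second we must check that $\g'(M)=\g$. Let $a$ be supported in a cube
$U$. In case (Diff), put $A=\sum x_j\partial_j$. The integral of $[A,a]$ is
$-(n+1)$ times that of $a$, so
$$
  a+\tfrac1{n+1}[A,a]\in\g_0(U).
$$
In case (Vol), we may assume $a=u\,dx_I$ with $|I|=n-2\ge1$. Choose $i\in I$
and $j\notin I$, and put $A=x_i\partial_i-x_j\partial_j$. Then
$L_Aa=(Au+u)\,dx_I$ has the same integral as $a$, so
$$
  Pa-[A,Pa]\in\g_0(U).
$$
In both cases, cutting off $A$ gives $Pa\in\g'(U)$, and a partition of unity
finishes the argument.

In case (Symp), normalize an arbitrary Hamiltonian $a$ to have mean zero, and
write $a\,\omega^{n/2}=d\beta$. Splitting $\beta$ by a partition of unity
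expresses $a$ as a sum of functions of integral zero supported in cubes. The
field of each summand lies in some $\g_0(U)$.
\end{proof}

\section{Waves and generic pairs}\label{sec:waves}

Let $a$ be a potential, $\varphi$ a smooth real function, and $\lambda>0$.
Then
\begin{equation}\label{eq:wave}
  P(e^{i\lambda\varphi}a)=e^{i\lambda\varphi}(Pa+i\lambda\,\sigma a),
\end{equation}
where the field $\sigma a$ is defined by
$\iota_{\sigma a}\omega=d\varphi\wedge a$, and $\sigma a=0$ in case (Diff).
The real and imaginary parts of this wave satisfy the exact identity
\begin{equation}\label{eq:Q}
  \bigl[P(\cos(\lambda\varphi)\,a),\,P(\sin(\lambda\varphi)\,a)\bigr]
  =\lambda\,Q_\varphi(a),
\end{equation}
where
$$
  Q_\varphi(a)=
  \begin{cases}
    d\varphi(a)\,a, & \text{in case (Diff)},\\[1mm]
    P(\iota_{Pa}\iota_{\sigma a}\omega), & \text{in cases (Vol) and (Symp)}.
  \end{cases}
$$
This follows from $\cos^2+\sin^2=1$, together with the Leibniz rule in the
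first case and \eqref{eq:brackets} in the others.

The \emph{phases} of a cube $U$ are the $n$ functions
$$
  x_1,\quad x_1+x_2,\quad\ldots,\quad x_1+x_n,
$$
extended smoothly from $\overline U$ to $M$. Each satisfies
$\partial_1\varphi=1$ on $U$.

\begin{lemma}\label{lem:span}
Let $U$ be a cube. The Lie algebra generated by the fields $Q_\varphi(a)$,
with $\varphi$ a phase of $U$ and $\supp a\subset U$, contains $\g'(U)$.
\end{lemma}

\begin{proof}
Let $b$ be a potential supported in $U$ with constant coefficients near
$\supp a$, and consider
$$
  Q_\varphi(a+b)-Q_\varphi(a)-Q_\varphi(b).
$$
In case (Diff), take $\varphi=x_1$ and $b=\partial_1$ near $\supp a$. The
expression is $a+dx_1(a)\,\partial_1$, and every element of $\g(U)$ has this
form.

In the other cases, $Pb=0$ near $\supp a$, and $\sigma b$ equals a constant
vector $v$ there. The expression is therefore
$P(\iota_{Pa}\iota_v\omega)=[Pa,v]$. The phases span the linear functions, so
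the constant forms $d\varphi\wedge b$ span all constant $(q-1)$-forms, and the
vectors $v$ span $\R^n$. Now apply Lemma~\ref{lem:cube}.
\end{proof}

For $X,Y\in\frX$, let $\calD(X,Y)$ be the closure of the derived algebra of
$\Lie\{X,Y\}$.

\begin{lemma}[Filtering]\label{lem:filter}
Let $X,Y\in\frX$, and suppose that $X\varphi=1$ near $\supp a$. Let $\calW$
be a closed subspace of $\g$ containing $P(\cos(\lambda\varphi)\,a)$ for
every $\lambda>0$. Then $Q_\varphi(a)\in\calD(X,Y+W)$ for generic
$W\in\calW$.
\end{lemma}

\begin{proof}
Fix increasing $C^k$ norms. Let $\mathcal O_k$ be the set of $W\in\calW$ for
which some element of the derived algebra of $\Lie\{X,Y+W\}$ is at $C^k$
distance less than $1/k$ from $Q_\varphi(a)$. These sets are open and
decrease with $k$. It suffices to prove that each $\mathcal O_k$ is
$C^k$-dense. They are then all $C^\infty$-dense, and Baire's theorem applies
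in the Fr\'echet space $\calW$. Since $Y$ is arbitrary, we need only
approximate $W=0$.

Write the wave \eqref{eq:wave} as $Z_\lambda=e^{i\lambda\varphi}A_\lambda$.
For every $j$, as $\lambda\to\infty$,
$$
  \|A_\lambda\|_{C^j}=O(\lambda),
  \qquad
  \|Z_\lambda\|_{C^j}=O(\lambda^{j+1}).
$$
Thus $W_\lambda=\lambda^{-k-2}(Z_\lambda+\overline{Z_\lambda})$ lies in
$\calW$ and tends to zero in $C^k$.

Put $r=2k+4$. The Chinese remainder theorem gives a complex polynomial $\pi$
with
$$
  \pi(t)\equiv1\pmod{(t-i)^r},
  \qquad
  \pi(t)\equiv0\pmod{t^r(t+i)^r}.
$$
Let $T=\lambda^{-1}\ad_X$. For a field $A$ supported in $\supp a$ we have
$T(e^{\pm i\lambda\varphi}A)=e^{\pm i\lambda\varphi}(\pm i+T)A$. Hence the
field $F_\lambda=\lambda^{k+2}\pi(T)(Y+W_\lambda)$ is equal to
$$
  \lambda^{k+2}\pi(T)Y
  +e^{i\lambda\varphi}\pi(i+T)A_\lambda
  +e^{-i\lambda\varphi}\pi(-i+T)\overline{A_\lambda}.
$$
Each of $\pi(T)$, $\pi(i+T)-1$, and $\pi(-i+T)$ is divisible by $T^r$, and so
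carries a factor $\lambda^{-r}$. Consequently
$$
  \|F_\lambda-Z_\lambda\|_{C^{k+1}}=O(\lambda^{k+2-r})=O(\lambda^{-k-2}).
$$
Since $\|Z_\lambda\|_{C^{k+1}}=O(\lambda^{k+2})$, identity \eqref{eq:Q} gives
$$
  \lambda^{-1}[\Re F_\lambda,\Im F_\lambda]
  =Q_\varphi(a)+O_{C^k}(\lambda^{-1}).
$$
Both $\Re F_\lambda$ and $\Im F_\lambda$ belong to $\Lie\{X,Y+W_\lambda\}$.
Therefore $W_\lambda\in\mathcal O_k$ for large $\lambda$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $X,Y\in\frX$, let $\Omega$ be an open set on which $X$ has no zero, and
let $\calW$ be a closed subspace of $\g$ containing $\g(\Omega)$. Then
$\g'(\Omega)\subset\calD(X,Y+W)$ for generic $W\in\calW$.
\end{proposition}

\begin{proof}
Cover $\Omega$ by countably many cubes $U\subset\Omega$ in which
$X=\partial_1$. Apply Lemma~\ref{lem:filter} to the phases of each $U$ and to
a countable dense subset of the potentials supported in $U$. Since
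$Q_\varphi$ is continuous, for generic $W$ the algebra $\calD(X,Y+W)$
contains all the fields of Lemma~\ref{lem:span}. Every point of $\Omega$ is
then good for it, and Lemma~\ref{lem:glue} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)}]
Let $U$ range over a countable base of $M$, and $Z$ over a countable dense
subset of $\g'(U)$. The pairs with $Z\in\calD(X,Y)$ form a $G_\delta$ subset
of $\g\times\g$. By Proposition~\ref{prop:local}, this subset is dense in the
open set of pairs for which $X$ or $Y$ has no zero in $\overline U$. Hence,
for a generic pair, every point at which $X$ or $Y$ is nonzero is good for
$\calD(X,Y)$.

Pairs without a common zero form an open set. It is dense by Sard's theorem,
because $\g\times\g$ spans the fibers of $TM\oplus TM$, which have dimension
$2n>n$. Thus $\g\subset\calD(X,Y)$ for a generic pair, by
Lemma~\ref{lem:glue}. The statement about flows follows from
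Lemma~\ref{lem:closed}.
\end{proof}

\section{Steering orbits through a small set}\label{sec:steer}

To spread good points over $M$, we need a flow whose orbits pass through a
prescribed open set. When $\omega$ is present, a large region cannot be
compressed into a small one. We move instead a sparse family of small balls
that intercepts the orbits.

\begin{lemma}\label{lem:steer}
Suppose $n\ge2$. Let $K$ be a finite union of disjoint closed round balls in
adapted charts. Let $B$ be open with $\overline B\subset K^\circ$, and let $V$
be a nonempty open subset of $O=M\setminus K$. In every class there is a
field $Y\in\frX$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Y=0$ on $B$;
\item $Y$ has only finitely many zeros in $O$;
\item the orbit of every point of $M\setminus K^\circ$ meets $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a preliminary field.}
Take any field in the given class. By adding fields of cut-off potentials,
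make it zero on $B$ and equal to $\partial_1$ near each component of
$\partial K$. Its zeros in $O$ now form a compact set. By Sard's theorem,
adding a suitable small element of $\g(O)$ makes them nondegenerate, and
hence finite in number. Since $O$ is connected, an element of $G$ supported
in $O$ moves them into $V$. Call the resulting field $Y_1$.

A line through a boundary point of a round ball contains exterior points
arbitrarily near that point. Hence every orbit of $Y_1$ through
$M\setminus K^\circ$ meets $O$.

\emph{Step 2: disjoint transversals.}
Choose a nonempty open set $V'$ that contains the zeros of $Y_1$ in $O$ and
satisfies $\overline{V'}\subset V$. The points of $M\setminus K^\circ$ whose
orbits miss $V'$ form a compact set $\Sigma$. Each of these orbits passes
through a point of $O$ where $Y_1\ne0$. We can therefore find finitely many
flow boxes $\Delta\times[-\delta,\delta]\subset O$, in which $Y_1$ is the
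vertical unit field, and compact sets $\Delta'\subset\Delta^\circ$, such that
every orbit through $\Sigma$ meets one of the sets $\Delta'\times\{0\}$. Take
the boxes so small that each lies in $V$ or misses $\overline{V'}$.

A \emph{plaque} is a closed horizontal $(n-1)$-cube in the interior of one of
the boxes. We choose finitely many disjoint plaques meeting every orbit
through $\Sigma$, treating the boxes in turn. Each vertical segment over
$\Delta'$ meets the plaques already chosen in a finite set, by
transversality. It therefore passes through the center of a small plaque
disjoint from them. Finitely many such plaques meet all the segments over
$\Delta'$, and a slight change of their heights makes them mutually disjoint.

Let $C\subset V$ be the union of $\overline{V'}$ and the plaques contained in
$V$, and let $T$ be the union of the remaining plaques. Then $C$ and $T$ are
disjoint compact subsets of $O$, and every orbit through $M\setminus K^\circ$
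meets $C\cup T$. It now suffices to find $h\in G$, supported in
$O\setminus C$, such that $h^{-1}(V)$ meets every orbit through $T$. The field
$Y=h_*Y_1$ will then have the required properties.

\emph{Step 3: paths into $V$.}
There is a smooth isotopy $\psi_t$, $0\le t\le1$, starting at the identity
and compactly supported in $O\setminus C$, with $\psi_1(T)\subset V$. It need
not preserve $\omega$. Indeed, every component of $O\setminus C$ has a limit
point in $C$ and so meets $V$. The centers of the plaques can thus be moved
into $V$ within $O\setminus C$, and we precede this motion by shrinking each
plaque sufficiently toward its center.

Choose finitely many potentials $e_j$ whose fields span every tangent space
of $M$, and smooth functions $u_j$ such that
$$
  \partial_t\psi_t(x)=\sum_ju_j(t,x)\,(Pe_j)(\psi_t(x)).
$$
For each fixed $x$, let $\theta_t^x$ be the isotopy with time-dependent
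potential $\sum_ju_j(t,x)e_j$. Then $\theta_t^x(x)=\psi_t(x)$. Fix a
Riemannian metric. By compactness, the maps $\theta_t^x$ and $\psi_t^{\pm1}$
have a common Lipschitz constant $\kappa$.

\emph{Step 4: a sparse set of centers.}
For small $\varepsilon>0$ we construct a finite set $F$, within
$O(\varepsilon)$ of $T$, whose points are more than $4\kappa^2\varepsilon$
apart and whose $\varepsilon$-balls together meet every orbit through $T$.

In each plaque of $T$ take a grid of mesh $\alpha\varepsilon$. Here $\alpha$
is a constant so small that the $\varepsilon$-balls about the grid points
meet all the vertical segments through the plaque, even after the points are
independently moved a little in the vertical direction. Color the grid points
by the residues modulo an integer $R$ of their grid coordinates. Number the
colors $1,\ldots,R^{n-1}$, and raise the points of color $j$ by
$jR\alpha\varepsilon$. Two resulting points from the same plaque differ by at
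least $R\alpha\varepsilon$ in some coordinate. A large $R$, independent of
$\varepsilon$, gives them the required separation. Points from different
plaques remain a fixed distance apart as $\varepsilon\to0$.

\emph{Step 5: transport.}
At each time $t$, the balls of radius $2\kappa\varepsilon$ about the points
$\psi_t(x)$, $x\in F$, are disjoint. For small $\varepsilon$ they stay in a
compact subset of $O\setminus C$, and at $t=1$ they lie in $V$. For each
$x\in F$, multiply the potential of $\theta_t^x$ by a cutoff, smooth in $t$,
that is supported in the corresponding ball and equals one near the
concentric closed ball of radius $\kappa\varepsilon$. The sum of these
potentials generates an isotopy $h_t$ in $G$ that agrees with $\theta_t^x$ on
the $\varepsilon$-ball about $x$. Thus $h=h_1$ maps all these
$\varepsilon$-balls into $V$.
\end{proof}

\section{One diffeomorphism and one flow}\label{sec:flow}

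This section proves Proposition~\ref{prop:flow}. Lemma~\ref{lem:filter}
requires a field $X$ that stays fixed while $Y$ varies, whereas $f^*Y$ varies
with $Y$. The remedy depends on whether $f$ is an involution.

If $f^2\ne\id$, choose a closed round ball $K_0$ in an adapted chart such that
$f^{-1}K_0$, $K_0$, and $fK_0$ are pairwise disjoint, and put
$K=K_0\cup f^{-1}K_0$. The second ball is round in the chart transported by
$f$. If $f^2=\id$, choose $K_0$ disjoint from $fK_0$ and put $K=K_0$. In
either case, let $B$ and $B_1$ be open balls with disjoint closures in
$K_0^\circ$.

Choose a field $Y_0$ in the given class that vanishes on $B\cup B_1$, and
also on $f^{-1}B_1$ when $f^2\ne\id$. For $n\ge2$ we take it from
Lemma~\ref{lem:steer}, with $V=fB_1$. For $n=1$ we take any such field with no
zero in $M\setminus K^\circ$. In both cases $f^*Y_0$ has only finitely many
zeros in $K_0$.

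We seek $Y=Y_0+W$, with $W$ in a closed subspace $\calW\subset\g$ specified
below. Let $H$ be the closure of the group generated by $f$ and the flow of
$Y$. Good points are understood with respect to $\calL=\calL(H)$, which
contains $Y$ and $f^*Y$. We first show that, for generic $W\in\calW$,
\begin{equation}\label{eq:most}
  \text{all but countably many points of $B_1$ are good.}
\end{equation}

\subsection*{The case $f^2\ne\id$}

Put
$$
  \calW=\{W\in\g:\supp W\subset\overline{B_1}\},
  \qquad
  X=f^*Y_0.
$$
Then $f^*Y=X+f^*W$, and $f^*W$ is supported in the closure of $f^{-1}B_1$.
Every field obtained from $Y$ by repeated application of $\ad_X$ and $\ad_Y$
vanishes on $f^{-1}B_1$, and so commutes with $f^*W$. On such fields $\ad_X$
agrees with $\ad_{f^*Y}$. It follows that $\calD(X,Y)\subset\calL$. By
Proposition~\ref{prop:local}, for generic $W$ every point of $B_1$ at which
$X\ne0$ is good. This proves \eqref{eq:most}.

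\subsection*{The case of an involution}

Now put
$$
  \calW=\{W\in\g: f^*W=-W,\ \supp W\subset\overline{B_1}\cup f\overline{B_1}\},
$$
and
$$
  X=Y+f^*Y=Y_0+f^*Y_0,
  \qquad
  J=Y-f^*Y.
$$
Both fields lie in $\calL$. The first is $f$-invariant, is independent of $W$,
and has finitely many zeros in $B_1$. The second satisfies $f^*J=-J$ and
equals $2W-X$ on $B_1$. The restrictions to $B_1$ of fields in $\calW$
include $\g(B_1)$. By Sard's theorem, applied on a compact exhaustion of
$B_1$, the zeros of $J$ in $B_1$ are therefore nondegenerate for generic $W$.
In particular, there are only countably many.

Cover $\{x\in B_1:X(x)\ne0\}$ by countably many cubes $U\subset B_1$ in which
$X=\partial_1$. Let $\varphi$ be a phase of $U$ and let $\supp a\subset U$.
Apply Lemma~\ref{lem:filter} to the potential $a-f^*a$ and to a function equal
to $\varphi$ on $U$ and to $\varphi\circ f$ on $fU$. The associated waves
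belong to $\calW$. Since $Q_\varphi$ is quadratic and local, we obtain
$$
  Q_\varphi(a)+f^*Q_\varphi(a)\in\calL
$$
for generic $W$. As before, separability lets us assume this for all $U$,
$\varphi$, and $a$ at once. The map $Z\mapsto Z+f^*Z$ is a Lie homomorphism on
$\g(U)$, so Lemma~\ref{lem:span} gives
\begin{equation}\label{eq:even}
  Z+f^*Z\in\calL
  \qquad\text{for all }Z\in\g'(U).
\end{equation}

We use $J$ to separate the two summands. For $Z\in\g'(U)$,
$$
  [J,Z]-f^*[J,Z]=[J,Z+f^*Z]\in\calL.
$$
Adding \eqref{eq:even}, applied to $[J,Z]\in\g'(U)$, shows that
$[J,\g'(U)]\subset\calL$.

Let $x\in U$ with $J(x)\ne0$. Choose $t>0$ and a cube $U'\ni x$ such that
$\Phi_J^s(U')\subset U$ for $|s|\le t$, while $U'$, $\Phi_J^t(U')$, and
$\Phi_J^{-t}(U')$ are pairwise disjoint. Since $\calL$ is closed, every
$Z\in\g'(U')$ satisfies
$$
  Z-(\Phi_J^{\pm t})_*Z
  =\int_0^{\pm t}[J,(\Phi_J^s)_*Z]\,ds\in\calL.
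$$
For $Z_1,Z_2\in\g'(U')$, disjointness of supports gives
$$
  [Z_1,Z_2]
  =\bigl[Z_1-(\Phi_J^t)_*Z_1,\ Z_2-(\Phi_J^{-t})_*Z_2\bigr]\in\calL.
$$
By Lemma~\ref{lem:cube}, $x$ is good. This proves \eqref{eq:most} for
involutions.

\subsection*{From one ball to the whole manifold}

In either case, choose $W$ satisfying \eqref{eq:most} and two further
conditions. First, $W$ is nonzero at the finitely many zeros of $X$ in $B_1$;
this is an open dense condition. Second, $W$ is so small that $Y$ retains
property (iii) of Lemma~\ref{lem:steer}, which is open because
$M\setminus K^\circ$ is compact. For $n=1$ we require instead that $Y$ have no
zero in $M\setminus K^\circ$.

By the first condition, $Y$ and $f^*Y$ have no common zero in $B_1$. Every
point of $B_1$ thus lies on a nonconstant orbit of a flow in $H$, and by
\eqref{eq:most} that orbit contains a good point. Hence all points of $B_1$
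and of $fB_1$ are good.

If $n\ge2$, property (iii) shows that all points of $M\setminus K^\circ$ are
good. This set contains $fK_0$, so invariance under $f$ takes care of $K$. If
$n=1$, each component of $M\setminus K^\circ$ lies in one orbit of $Y$ and
meets $K$. Goodness passes from $fB_1$ to $fK_0$, then to $K$, and then to
every such component.

Lemmas~\ref{lem:glue} and~\ref{lem:closed} now give $G\subset H$. Finally,
$Y=Y_0$ on $B\cup fB$, so $Y$ vanishes on $B$ and has only finitely many
zeros in $fB$. This proves Proposition~\ref{prop:flow}.

\section{From a flow to a single diffeomorphism}\label{sec:discrete}

Let $f$, $Y$, $B$, and $p$ be as in Proposition~\ref{prop:flow}. A \emph{word}
is a finite product of \emph{letters} $f^{\pm1}$ and $\Phi_Y^t$, $t\in\Q$.
Every element of $G$ is a limit of words.

\subsection*{A bracket with small support}

\begin{lemma}\label{lem:words}
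There are disjoint nonempty open sets $B_0,U\subset B$ and words
$\gamma_1,\ldots,\gamma_m$ with the following properties, where
$Y_i=(\gamma_i)_*Y$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The sets $\gamma_i(B_0)$ cover $M\setminus B$.
\item The field $E=[Y_1,[Y_2,\ldots,[Y_{m-1},Y_m]\ldots]]$ is nonzero at some
point $p'\in U$.
\item When $\gamma_i^{-1}$ is applied to $U$ letter by letter, the first
letter applied is $f$, and every image after that, including
$\gamma_i^{-1}(U)$, is disjoint from $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a ball $B_0\subset B$ with $p\notin\overline{B_0}$. Since
$Y(f(p))\ne0$, the point $f(p)$ is not in $B$. For each $x\in M\setminus B$,
transitivity on pairs gives $\gamma\in G$ with $\gamma(f(p))=p$ and
$x\in\gamma(B_0)$. By compactness we obtain $\gamma_1,\ldots,\gamma_m\in G$,
with $m\ge2$, such that (i) holds and every $Y_i(p)$ is nonzero.

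Suppose that two fields $A,A'$ are nonzero at $p$. In an adapted chart
centered at $p$, choose a linear function $\ell$ that is nonzero on $A(p)$ and
on $A'(p)$. Some $Z\in\g(B)$ equals $\ell^2v$ near $p$, for a constant vector
$v\ne0$. When $\omega$ is present, we obtain it by cutting off the potential
$\frac13\ell^3b$, with $b$ constant and $d\ell\wedge b\ne0$. Then
$$
  [[Z,A],A'](p)=2\,\ell(A(p))\,\ell(A'(p))\,v\ne0,
$$
so $[(\Phi_Z^s)_*A,A'](p)\ne0$ for some $s$.

Apply this for $i=m-1,\ldots,1$, with $A=Y_i$ and with $A'$ the nested
bracket of $Y_{i+1},\ldots,Y_m$, each time replacing $\gamma_i$ by
$\Phi_Z^s\gamma_i$. Since $Z$ is supported in $B$, property (i) is
unaffected, and at the end $E(p)\ne0$. Both conditions are open, so we may
take the $\gamma_i$ to be words.

Let $F$ be the finite set consisting of $p$ and its successive images under
the letters of each $\gamma_i^{-1}$. Put
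$$
  \delta=f^{-1}\Phi_Y^sf,
  \qquad
  p'=\delta(p).
$$
Because $Y(f(p))\ne0$, we have $p'\in B\setminus(\overline{B_0}\cup F)$ for
small rational $s>0$. Replace each $\gamma_i$ by $\delta\gamma_i$. For small
$s$ property (i) persists, and (ii) holds because $E$ is replaced by
$\delta_*E$.

The successive images of $p'$ under the new inverse words are
$\Phi_Y^s(f(p))$, $f(p)$, and points of $F$. The first two lie outside $B$,
since $Y$ is nonzero there. Hence none of them is $p'$, and a small
neighborhood $U$ of $p'$ satisfies (iii).
\end{proof}

For a positive integer $N$, put
$$
  g_0=\Phi_Y^{1/N},
  \qquad
  g_i=\gamma_ig_0\gamma_i^{-1}=\Phi_{Y_i}^{1/N},
  \qquad
  w=[g_1,[g_2,\ldots,[g_{m-1},g_m]\ldots]].
$$
The formula for iterated commutators of flows \cite{MauhartMichor} gives
$w=\id+N^{-m}E+O(N^{-m-1})$, uniformly in local coordinates. The usual error
estimate for Euler's method then shows that, for each fixed $T>0$,
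\begin{equation}\label{eq:euler}
  \max_{|j|\le TN^m}
  \operatorname{dist}_{C^0}\bigl(w^j,\Phi_E^{j/N^m}\bigr)\longrightarrow0
  \qquad(N\to\infty).
\end{equation}

\subsection*{Choosing the second generator}

We make the following choices before fixing $N$.

Take an open set $U_1\ni p'$ with $\overline{U_1}\subset U$. Since
$E(p')\ne0$, there are $s>0$ and a cube $D\ni p'$ such that
$\Phi_E^t(\overline D)\subset U_1$ for $|t|\le7s$, and the sets
$\Phi_E^{js}(\overline D)$, $j=-7,\ldots,7$, are pairwise disjoint.

Take a smaller cube $D'$ with closure in $D$, and $A_1\in\g(D)$ equal to
$\partial_1$ on $D'$. Proposition~\ref{prop:local} provides $A_2\in\g$,
supported in $\overline{D'}$, such that
\begin{equation}\label{eq:seed}
  \g'(D')\subset\calD(A_1,A_2).
\end{equation}
Put $A_3=\sqrt2\,A_1$ and $A_4=\sqrt2\,A_2$.

Since $G$ is transitive, there are finitely many words $\beta_k$ such that
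the sets $\beta_k(D')$ cover $M$. By Lemma~\ref{lem:words}(i), there are also
compact sets $C_i\subset\gamma_i(B_0)$ and $\eta>0$ such that the $\eta$-ball
about any point of $M\setminus B$ lies in some $C_i$.

Now fix $N$ divisible by the denominators of all times occurring in the words
$\gamma_i$ and $\beta_k$. Put $\nu=\lfloor sN^m\rfloor$ and $h=w^\nu$. We take
$N$ so large that:
\begin{enumerate}[label=(\arabic*$'$)]
\item $w^j(\overline D)\subset U_1$ for $|j|\le7\nu$, and the sets
$h^j(\overline D)$, $|j|\le7$, are pairwise disjoint;
\item when $w$ is expanded into factors $g_i^{\pm1}$ and applied factor by
factor, every point stays at distance less than $\eta$ from its starting
position, and points of $\overline{U_1}$ stay in $U$.
\end{enumerate}
The first condition is possible by \eqref{eq:euler}. The second is possible
because the number of factors depends only on $m$.

Let $(d_1,d_2,d_3,d_4)=(0,1,3,7)$. The twelve differences $d_j-d_i$, $i\ne j$,
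are distinct and nonzero. For $\tau>0$ define
$$
  Z=\tau\sum_{j=1}^4(h^{d_j})_*A_j\in\g,
  \qquad
  g=\Phi^1_{Y/N+Z},
  \qquad
  \Gamma=\langle f,g\rangle.
$$
The field $Z$ is supported in $U_1\subset B$, so it commutes with $Y$ and
$g=g_0\Phi_Z^1$.

In the words $\gamma_i$ and $\beta_k$, replace each letter $\Phi_Y^t$ by
$g^{Nt}=\Phi_Y^t\Phi_Z^{Nt}$. This gives elements
$\widetilde\gamma_i,\widetilde\beta_k\in\Gamma$. Put
$$
  \widetilde g_i=\widetilde\gamma_i\,g\,\widetilde\gamma_i^{-1},
  \qquad
  \widetilde w=[\widetilde g_1,[\widetilde g_2,\ldots,
  [\widetilde g_{m-1},\widetilde g_m]\ldots]]\in\Gamma.
$$
As $\tau\to0$, each of these elements converges to its counterpart without a
tilde. Take any $\tau$ so small that the sets $\widetilde\beta_k(D')$ cover
$M$, that $C_i\subset\widetilde\gamma_i(B_0)$, and that $(2')$ also holds for
$\widetilde w$.

\begin{lemma}\label{lem:shift}
The diffeomorphism $\widetilde w$ is the identity on $M\setminus B$ and agrees
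with $w$ on $U_1$.
\end{lemma}

\begin{proof}
Since $g$ is the identity on $B_0$, each $\widetilde g_i$ is the identity on
$C_i$. Let $x\in M\setminus B$. By $(2')$, the evaluation of
$\widetilde w(x)$ takes place entirely within one $C_i$, so the factors
$\widetilde g_i^{\pm1}$ may be deleted. A nested commutator becomes trivial
when one of its entries is replaced by the identity. Hence
$\widetilde w(x)=x$.

Next, $g^{Nt}=\Phi_Y^t$ outside $U$. Lemma~\ref{lem:words}(iii) therefore
implies that $\widetilde\gamma_i^{-1}=\gamma_i^{-1}$ on $U$. Suppose that $x$
and $g_i^{\pm1}(x)$ both lie in $U$. Since $\gamma_i^{-1}(x)\notin U$,
$$
  g^{\pm1}\widetilde\gamma_i^{-1}(x)
  =g_0^{\pm1}\gamma_i^{-1}(x)
  =\gamma_i^{-1}g_i^{\pm1}(x)
  =\widetilde\gamma_i^{-1}g_i^{\pm1}(x).
$$
Thus $\widetilde g_i^{\pm1}(x)=g_i^{\pm1}(x)$. By $(2')$, this applies at every
step in the evaluation of $w$ at a point of $U_1$.
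\end{proof}

\subsection*{Recovering the local flows}

Put $\widetilde h=\widetilde w^{\,\nu}\in\Gamma$. It is the identity outside
$B$, while $g_0$ is the identity on $B$, so the two commute. By
Lemma~\ref{lem:shift} and $(1')$, we also have $\widetilde h^j=h^j$ on $D$ for
$|j|\le7$. Hence $\Gamma$ contains the four elements
$$
  c_i=\widetilde h^{-d_i}\,g\,\widetilde h^{d_i}=g_0\,\Phi_{Z_i}^\tau,
  \qquad
  Z_i=\sum_{j=1}^4(h^{d_j-d_i})_*A_j.
$$

Each $c_i$ preserves each of the sets $h^d(D)$, $|d|\le7$. On $D$ it acts as
$\Phi_{A_i}^\tau$. On $h^d(D)$ with $d\ne0$, at most one of the $c_i$ acts
nontrivially, because the differences $d_j-d_i$ are distinct. On the rest of
$M$ all four agree with $g_0$. Their restrictions to $M\setminus D$ therefore
commute.

Let $H_0$ be the closure of the group generated by the four maps
$\Phi_{A_i}^\tau$, all of which are supported in $D$. By the preceding
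paragraph, the commutator of two products of the $c_i^{\pm1}$ equals the
commutator of the corresponding products of the $\Phi_{A_i}^{\pm\tau}$.
Passing to limits, we see that $\overline\Gamma$ contains the commutator of
any two elements of $H_0$.

Since $\Z+\sqrt2\,\Z$ is dense in $\R$, the group $H_0$ contains the flows of
$A_1$ and $A_2$. By \eqref{eq:seed}, $\g'(D')\subset\calL(H_0)$.
Lemmas~\ref{lem:cube} and~\ref{lem:closed}(ii) now give
$$
  \g'(D')=[\g'(D'),\g'(D')]\subset\calL(\overline\Gamma).
$$
The sets $\widetilde\beta_k(D')$ cover $M$, so every point is good for
$\calL(\overline\Gamma)$. Lemmas~\ref{lem:glue} and~\ref{lem:closed}(iii)
yield $G\subset\overline\Gamma$. This proves Proposition~\ref{prop:discrete}.

\subsection*{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(a)}]
Apply Proposition~\ref{prop:flow} with the class zero, and then
Proposition~\ref{prop:discrete}. The field $Y/N+Z$ belongs to $\g$ and can be
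taken arbitrarily small. Its time-one map and $f$ generate a subgroup of $G$
whose closure contains $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flux}]
Put $\mathcal V=H^{q-1}(M;\R)$, a space of dimension $b_1(M)$. We use the
following known facts. There is a continuous surjective homomorphism
$$
  \Flux:G^+\longrightarrow\mathcal V/\Pi,
  \qquad
  \Flux(\Phi_X^t)=t[\iota_X\omega]\bmod\Pi,
$$
with kernel $G$ \cite{Banyaga}. The group $\Pi$ is discrete. For a volume form
this holds because its elements have periods in $\operatorname{vol}(M)\Z$, and
for a symplectic form it is Ono's theorem \cite{Ono}. Thus $\mathcal V/\Pi$ is
the product of $\R^b$ and a torus, and the torus is trivial exactly when
$\Pi=0$.

If $\mathcal V\ne0$, a dense subgroup of $\mathcal V$ needs at least
$\dim\mathcal V+1$ generators. Hence a dense subgroup of $\mathcal V/\Pi$
needs at least $b+1$, and by Kronecker's theorem $b+1$ suffice. A linear
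subspace of $\mathcal V$ with dense image in $\mathcal V/\Pi$ must map onto
$\R^b$. If its dimension is exactly $b$, it is complementary to the span of
$\Pi$. Its image is then closed, and is the whole group only if $\Pi=0$. So
the least number of one-parameter groups generating a dense subgroup of
$\mathcal V/\Pi$ is $b$ if $\Pi=0$, and $b+1$ otherwise. Since $G^+$ is not
abelian, the stated numbers are lower bounds.

For the upper bounds, note that a closed subgroup $H$ of $G^+$ that contains
$G$ and has dense flux image is all of $G^+$. Indeed, choose fields $X_v$ of
class $v$, depending linearly on $v\in\mathcal V$. The set of $v$ with
$\Phi^1_{X_v}\in H$ is closed, and it is the preimage of $\Flux(H)$, so it is
all of $\mathcal V$.

For (a), let $r=\max\{2,b+1\}$ and choose $v_1,\ldots,v_r\in\mathcal V$ whose
images generate a dense subgroup of $\mathcal V/\Pi$. For $i<r$ choose
$f_i\in G^+$ with flux $v_i$. After multiplying by an element of $G$, we may
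assume $f_1\ne\id$. Propositions~\ref{prop:flow} and~\ref{prop:discrete},
applied to $f_1$ and the class $v_r$, give an element $g$ with flux $v_r/N$
such that the closure of $\langle f_1,g\rangle$ contains $G$. Then
$f_1,\ldots,f_{r-1},g$ generate a dense subgroup of $G^+$.

For (b), let $r$ be the stated number, and choose $v_1,\ldots,v_r$ whose span
has dense image. Take nonzero fields $X_i$ of class $v_i$ for $i<r$. As the
last field take the one given by Proposition~\ref{prop:flow} for the class
$v_r$ and any $f=\Phi_{X_1}^t\ne\id$.
\end{proof}

\section{Related work}\label{sec:related}

The closest results are those of DeTurck \cite{DeTurck} and of Jiang and Chen
\cite{JiangChenS2,JiangChen}. They have features that the present method does
not provide: DeTurck's fields are given by short formulas, and the fields of
Jiang and Chen generate the Lie algebra of algebraic vector fields without
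passing to a closure. Theorem~\ref{thm:main} extends the resulting statements
about dense subgroups to all closed connected manifolds, to generic pairs of
flows, and to pairs of diffeomorphisms with one member prescribed. For the
control-theoretic meaning of such statements see
\cite{AgrachevSarychev,AgrachevKazandjian}.

The property that every nonidentity element belongs to a generating pair is
known as $\frac32$-generation. It was proved for finite simple groups by
Guralnick and Kantor \cite{GuralnickKantor}, and for Thompson's group $T$ by
Bleak, Harper, and Skipper \cite{BHS}. Beldiev and Pogudin
\cite{BeldievPogudin} established an analogue for the Lie algebra of
polynomial vector fields of constant divergence. Theorem~\ref{thm:main}(a) is
a topological version for diffeomorphism groups.

Several devices above are adapted from earlier work. Separating components by
a polynomial in an adjoint operator goes back to Kuranishi \cite{Kuranishi}
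and is central to \cite{DeTurck,JiangChen}. Lemma~\ref{lem:filter} uses
approximate eigenvectors in place of exact ones. Obtaining a slow term from
the quadratic interaction of a fast cosine and sine is familiar from Nash
\cite{Nash} and from oscillatory control. The transport of many small balls
in Lemma~\ref{lem:steer} is in the spirit of Katok \cite{Katok}. Storing
several elements at positions with distinct differences, and retrieving their
commutators, is the wreath-product device of B.~H. Neumann and H.~Neumann
\cite{Neumann}. Akhmedov and Cohen \cite{AkhmedovCohen,Akhmedov} likewise
store maps close to the identity on disjoint intervals or balls. Replacing a
flow by its maps at times $1$ and $\sqrt2$ is a standard step, used also in
\cite{JiangChen}.

\end{document}
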